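# Every three-dimensional Reeb flow has two or infinitely many closed orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Reeb flow of a smooth contact form on a closed connected three-manifold has either exactly two or infinitely many simple closed orbits. This was previously known when the contact form is nondegenerate, or when the contact structure has torsion first Chern class. The main new step is a Dehn surgery along closed orbits which replaces them by invariant solid tori. The surgery makes the Chern class torsion, and the solid tori cannot be crossed by holomorphic curves of small energy.

## 1. Introduction

Let $Y$ be a closed connected three-manifold with a smooth contact form $\lambda$, contact structure $\xi=\ker\lambda$ and Reeb vector field $R$. Taubes [T1] proved the Weinstein conjecture: $R$ has a closed orbit. We determine how many simple closed orbits it can have.

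**Theorem A.** *Every contact form on a closed connected three-manifold has either exactly two or infinitely many simple closed Reeb orbits.*

This is the *two or infinity conjecture*. The previous results are as follows.

- Cristofaro-Gardiner and Hutchings [CH] proved that there are always at least two simple closed orbits.
- Hofer, Wysocki and Zehnder proved the dichotomy for strictly convex hypersurfaces in $\mathbb R^4$ [HWZ1] and for generic star-shaped ones [HWZ3].
- Cristofaro-Gardiner, Hutchings and Pomerleano [CHP] proved it when $\lambda$ is nondegenerate and $c_1(\xi)$ is torsion.
- Colin, Dehornoy and Rechtman [CDR] proved it for all nondegenerate $\lambda$.
- Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu [CHHL2] proved it whenever $c_1(\xi)$ is torsion.

The general case is stated as open in [CHHL2, §1.4] and in Hutchings's 2026 survey [H4, §1.5].

Flows with exactly two simple closed orbits are described in [CHHL1]. That description and Theorem A give the following.

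**Corollary B.** *If a Reeb flow on a closed connected three-manifold $Y$ has finitely many simple closed orbits, then it has exactly two, both are irrationally elliptic, $Y$ is $S^3$ or a lens space, and $\xi$ is universally tight. On every other closed connected three-manifold, every Reeb flow has infinitely many simple closed orbits.*

We prove a stronger statement, which also restricts flows with infinitely many closed orbits. For a simple closed orbit $x$, write $\mathcal A(x)$ for its period and $\theta(x)\in\mathbb R/\mathbb Z$ for the rotation number of its linearized return map.

**Theorem C.** *Suppose that $\lambda$ has at least three simple closed orbits, that the periods of its simple closed orbits are bounded, and that their rotation numbers form a finite subset of $\mathbb R/\mathbb Z$. Then every Reeb orbit is closed.*

Finitely many circles cannot cover $Y$, so Theorem C and [CH] imply Theorem A. Here is another consequence.

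**Corollary D.** *If $\lambda$ is real-analytic, then all orbits are closed, or there are exactly two simple closed orbits, or there are simple closed orbits of arbitrarily large period.*

*Proof.* Let $\phi^t$ be the flow, and suppose the simple periods lie in a compact interval $I$. The compact semianalytic set $\{(y,t)\in Y\times I:\phi^t(y)=y\}$ has finitely many components. A simple closed orbit $x$ with $\theta(x)\ne0$ is nondegenerate, so $x\times\{\mathcal A(x)\}$ is one of these components. Thus there are finitely many rotation numbers, and Theorem C and [CH] apply. ∎

### The idea

Seiberg–Witten theory, through embedded contact homology (ECH), supplies chains of $k$ holomorphic curves of index two with total energy $O(\sqrt k)$. The plan of finding a cylinder of small energy in such a chain, and sweeping out the manifold with its deformations, comes from [HT], [CHP] and [CHHL2]. It requires a bound on the Chern class term in the index formula. This is where those last two papers assume that $c_1(\xi)$ is torsion.

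We change the manifold instead. We choose at least three closed orbits and replace each by an invariant solid torus with a different meridian. Topologically this is an inadmissible transverse surgery (see [Co], [L]). A logarithmic cutoff lets us carry it out, even along hyperbolic or degenerate orbits, while controlling all closed orbits up to any prescribed period. For a suitable surgery coefficient, all these orbits become torsion in homology. Taubes's existence theorem then forces the new Chern class to be torsion (§§3–4).

We next find a cylinder of small energy by assigning weights to the ends of curves in the Fredholm index formula (§§5–6). The weights replace the "score" of [CHHL2]. The deformations of the cylinder sweep out the manifold. A cylinder has only two ends, so some deformation crosses a solid torus in which it has no end. This costs a definite amount of energy, which is a contradiction (§7).

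The proof does not use the earlier two or infinity theorems, Franks's theorem on annulus maps, or curves asymptotic to degenerate orbits.

## 2. Results that we use

In this section $\lambda$ is a nondegenerate contact form on a closed connected three-manifold $Y$. A simple closed orbit $x$ is then either *hyperbolic*, with $\theta(x)\in\{0,\frac12\}$, or *elliptic*, with $\theta(x)$ irrational. A trivialization $\tau$ of $\xi|_x$ lifts $\theta(x)$ to a real number $\theta_\tau(x)$. The $q$-fold cover of $x$ has Conley–Zehnder index
$$CZ_\tau(x^q)=\lfloor q\theta_\tau(x)\rfloor+\lceil q\theta_\tau(x)\rceil .$$

An *orbit set* is a finite sum $\alpha=\sum m_x x$ of simple closed orbits with positive integer multiplicities. We extend $\mathcal A$, and other functions of simple orbits, linearly to orbit sets. An *ECH generator* is an orbit set in which every hyperbolic orbit has multiplicity one.

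Let $s$ be the first coordinate on $\mathbb R\times Y$. We use $\mathbb R$-invariant almost complex structures $J$ which send $\partial_s$ to $R$ and restrict to a $d\lambda$-compatible complex structure on $\xi$. A *curve* is a $J$-holomorphic curve with finitely many positive and negative ends, each asymptotic to a closed orbit. A *current* is a finite sum of somewhere injective curves with positive integer multiplicities. The curves $\mathbb R\times x$ are the *trivial cylinders*.

The positive and negative ends of a curve $C$ define orbit sets $\alpha$ and $\beta$, and we say that $C$ goes from $\alpha$ to $\beta$. The form $d\lambda$ is nonnegative on $C$, and the *energy* of $C$ is
$$E(C)=\int_C d\lambda=\mathcal A(\alpha)-\mathcal A(\beta).$$
If $C$ is connected of genus $g$, its Fredholm index is
$$\operatorname{ind}(C)=2g-2+2c_\tau(C)+\sum_{\text{ends}}\bigl(1\pm CZ_\tau(x^q)\bigr). \tag{1}$$
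Here $\pm$ is the sign of the end, $x^q$ is its limit, and $c_\tau$ is the relative Chern number of $\xi$. A current also has an *ECH index* $I$, which depends only on its relative homology class and is additive under concatenation.

**(F1) Low index currents** [H1], [H3, Prop. 3.7]. For generic $J$, every current has $I\ge0$, with equality only for sums of trivial cylinders. Suppose that $I=1$, or that $I=2$ and $\alpha,\beta$ are ECH generators. Then the current is a sum of trivial cylinders and an embedded curve $C$ of multiplicity one with $\operatorname{ind}(C)=I(C)=I$.

**(F2) Partition conditions** [H1], [H3, §3.9]. Let $C$ be a nontrivial connected somewhere injective curve with $\operatorname{ind}(C)=I(C)$. Suppose its positive ends at covers of $x$ have total multiplicity $M$, and put $\theta=\theta_\tau(x)$. Consider the upper boundary of the convex hull of the lattice points $(j,l)$ with $0\le j\le M$ and $l\le j\theta$. The multiplicities of these ends are the horizontal displacements between consecutive lattice points on this path. For negative ends the same holds with $-\theta$ in place of $\theta$. In particular, an end at a hyperbolic orbit has multiplicity at most two.

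**(F3) Chains of curves.** Let $\lambda_*$ be any contact form with kernel $\xi$. There are a class $\Gamma\in H_1(Y;\mathbb Z)$ with $c_1(\xi)+2\,\mathrm{PD}(\Gamma)$ torsion, and a constant $C_0$, with the following property. Let $\lambda=f\lambda_*$ be nondegenerate with $0<f\le1$, let $y$ lie on no closed orbit, let $J$ be generic, and let $k\ge1$. Then there are ECH generators $\alpha_0,\dots,\alpha_k$ in the class $\Gamma$ with
$$\mathcal A(\alpha_j)\le C_0\sqrt k .$$
For each $j\geq 1$ there is a current from $\alpha_j$ to $\alpha_{j-1}$ which is a sum of trivial cylinders and a connected embedded curve $C_j$. This curve passes through $(0,y)$ and has $\operatorname{ind}(C_j)=I(C_j)=2$.

This is a standard combination of results; compare [CHHL2, §2]. The class $\Gamma$ exists because $c_1(\xi)$ is even. By Taubes's isomorphism [T2] and the nonvanishing theorem of Kronheimer and Mrowka [KM], there are nonzero homogeneous classes $\sigma_k\in ECH(Y,\xi,\Gamma)$ with $U\sigma_{k+1}=\sigma_k$ [CHP, Lemma A.1]. Their spectral invariants satisfy $c_{\sigma_k}(\lambda)\le c_{\sigma_k}(\lambda_*)=O(\sqrt k)$, by monotonicity [H2] and the Weyl law [CHR]. Applying the chain map $U$ $k$ times to a representative of $\sigma_k$ of least action gives a nonzero chain, and hence the $\alpha_j$. The currents counted by $U$ are described in [HT, Lemma 2.6].

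**(F4) Deformations of cylinders** [HWZ2], [W]. Let $C$ be an embedded cylinder of index two whose ends both have odd Conley–Zehnder index. Near $C$ the moduli space is a two-dimensional manifold. Each nonzero tangent vector to it is a nowhere vanishing section of the normal bundle of $C$. (The normal Chern number of $C$ is zero.)

We also use SFT compactness [BEHWZ], positivity of intersections, and the monotonicity lemma for the area of holomorphic curves.

## 3. Straightening the flow near finitely many orbits

From now on we assume that $\lambda$ satisfies the hypotheses of Theorem C and has a non-closed orbit. We will reach a contradiction.

Choose distinct simple closed orbits $\gamma_1,\dots,\gamma_m$, with $m\ge3$, whose classes span the subspace of $H_1(Y;\mathbb Q)$ spanned by all closed orbits. Put $\Lambda=\bigcup\gamma_i$ and $T_i=\mathcal A(\gamma_i)$. When working near a single $\gamma_i$ we drop the index $i$.

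### 3.1 Coordinates

On $\mathbb R/\mathbb Z\times\mathbb C$ use coordinates $(t,z)$. Write $z=\sqrt{r/\pi}\,e^{2\pi i\varphi}$ and $\lambda_{\rm std}=dt+r\,d\varphi$. For a positive function $H$, the Reeb flow of $T\lambda_{\rm std}/H$ is given by
$$T\dot t=H-\tfrac12 z\cdot\nabla H,\qquad T\dot z=i\nabla H+\tfrac12(\partial_tH)z, \tag{2}$$
where $\nabla$ is the gradient in $z$.

**Lemma 1.** *There are coordinates $(t,z)$, $|z|<\delta_0$, near $\gamma=\{z=0\}$ in which $\lambda=T\lambda_{\rm std}/H$ and*
$$H=1+\theta r+Q(e^{-2\pi i\theta t}z)+O(|z|^3).$$
*Here $\theta\in\mathbb R$ lifts $\theta(\gamma)$, and $Q$ is a real quadratic form such that the linear map $B=i\nabla Q$ has real eigenvalues. Moreover $Q=0$ unless $2\theta\in\mathbb Z$.*

*Proof.* The neighborhood theorem for transverse knots gives $\lambda=T\lambda_{\rm std}/H$ with $H(t,0)=1$. Since $\gamma$ is an orbit, $\nabla H(t,0)=0$. By (2), the quadratic part of $H$ is the Hamiltonian generating the linearized flow $\Psi(t)\in SL(2,\mathbb R)$.

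Every element of $SL(2,\mathbb R)$ is conjugate to a rotation or has the form $\pm e^B$, with $B$ traceless and with real eigenvalues. After a constant linear change of $z$ we may therefore assume $\Psi(1)=e^{2\pi i\theta}e^B$, with $\theta,B$ as in the statement. Then $F(t)=e^{2\pi i\theta t}e^{tB}\Psi(t)^{-1}$ is a smooth loop.

In the coordinates $(t,F(t)z)$ the old standard form becomes $(1+a_t(z))dt+r\,d\varphi$, with $a_t$ quadratic. Replacing $z$ by $z/\sqrt{1+a_t(z)}$ makes this a multiple of $\lambda_{\rm std}$ again and does not affect the linearization along $\gamma$. The linearized flow is now $e^{2\pi i\theta t}e^{tB}$, which is generated by $\theta r+Q(e^{-2\pi i\theta t}z)$. ∎

We take these neighborhoods of the $\gamma_i$ to be disjoint.

### 3.2 The approximating forms

Choose irrational numbers $\theta_n\to\theta$. Choose a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For large $n$, replace $H$ by
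$$H_n=1+\theta_nr+\chi\bigl(n^{-1}\log|z|\bigr)\,(H-1-\theta_nr).$$
On the tube $|z|\le e^{-2n}$ the new Reeb field is $T^{-1}(\partial_t+\theta_n\partial_\varphi)$. So the tube is invariant, its only simple closed orbit is $\gamma$, and all covers of $\gamma$ are nondegenerate.

Make this change near every $\gamma_i$. Then divide the resulting form by $1+h_n$, where $h_n$ vanishes on the tubes and $\|h_n\|_{C^n}\le e^{-5n}$. All closed orbits outside $\Lambda$ lie in the open complement of the tubes. The usual genericity argument therefore provides $h_n$ for which the result is nondegenerate. Call it $\lambda_n$, and keep the name $H_n$ for its local function.

The forms $\lambda_n$ have kernel $\xi$. They converge to $\lambda$ in $C^1(Y)$ and in $C^\infty_{\rm loc}(Y\setminus\Lambda)$. In particular their Reeb fields converge uniformly to $R$.

The logarithmic cutoff is nearly constant at each scale. Precisely, let $\nu_n\to0$ be any positive sequence. After passing to a subsequence, $\chi(n^{-1}\log|\nu_nz|)$ converges in $C^\infty_{\rm loc}(\{z\ne0\})$ to a constant $\chi_\infty\in[0,1]$. Hence
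$$\nu_n^{-2}\bigl(H_n(t,\nu_nz)-1\bigr)\longrightarrow\theta r+\chi_\infty Q(e^{-2\pi i\theta t}z)\qquad\text{in }C^2_{\rm loc}(\{z\neq0\}).$$
The perturbation $h_n$ does not affect this limit. On a fixed compact set its contribution vanishes unless $\nu_n\ge \text{const}\cdot e^{-2n}$, and in that case it is $O(e^{-n})$.

By (2), the Reeb fields in the rescaled coordinates $(t,z/\nu_n)$ converge in $C^1_{\rm loc}(\{z\ne0\})$. Parametrized by $t$, the limit flow is
$$z\longmapsto e^{2\pi i\theta t}e^{t\chi_\infty B}z. \tag{3}$$
Its rotation number is $\theta$, whatever the value of $\chi_\infty$.

### 3.3 Orbits of bounded period

**Lemma 2.** *For a sequence of indices $n\to\infty$, let $x_n\not\subset\Lambda$ be simple closed orbits of $\lambda_n$ with bounded periods. After passing to a subsequence, $x_n$ converges to the $d$-fold cover of a simple closed orbit $\sigma$ of $\lambda$, and:*

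1. *$\theta(x_n)\to d\,\theta(\sigma)$.*
2. *If $\theta(\sigma)$ is irrational, then $d=1$. If it is rational with denominator $b$, then $d$ divides $b$.*
3. *If $\sigma\subset\Lambda$, then the winding number of $z$ along $x_n$ is bounded. So is the real rotation number of $x_n$ in the trivialization $dz:\xi\to\mathbb C$.*

*Proof.* The Reeb fields converge uniformly to a nonvanishing field, so the periods are bounded away from zero. The Arzelà–Ascoli theorem gives $\sigma$ and $d$.

We use an observation going back to Shub and Sullivan [SS]:

$(*)$ *Let $g_n\to g$ in $C^1$ near a fixed point $u$ of $g$. Suppose that no eigenvalue of $Dg(u)$ is a root of unity different from $1$. If $u_n\to u$ and $g_n^d(u_n)=u_n$, then $g_n(u_n)=u_n$ for large $n$.*

Indeed, otherwise divide the identity $\sum_{j=0}^{d-1}\bigl(g_n^j(g_nu_n)-g_n^j(u_n)\bigr)=0$ by $|g_nu_n-u_n|$. In the limit we get a unit vector in the kernel of $\sum_{j=0}^{d-1}Dg(u)^j$, which is invertible.

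Suppose first that $\sigma\not\subset\Lambda$. The return maps $f_n$ on a small disk transverse to $\sigma$ converge smoothly to the return map $f$ of $\lambda$. The orbit $x_n$ gives a point $u_n$ of minimal period $d$ converging to the fixed point $u$ of $f$ on $\sigma$. Continuity of the rotation number gives part 1. If $\theta(\sigma)$ is irrational, apply $(*)$ to $f_n$. If it has denominator $b$, then $Df^b(u)$ has positive real eigenvalues, and we apply $(*)$ to $f_n^b$. This gives part 2.

Now suppose that $\sigma=\gamma\subset\Lambda$. Choose a point $(0,z_n)$ on $x_n$ and rescale by $\nu_n=|z_n|>0$. Along a subsequence, $u_n=z_n/\nu_n$ converges to a unit vector $u$. By (3), the rescaled return maps $f_n$ converge in $C^1_{\rm loc}(\mathbb C\setminus0)$ to $P=e^{2\pi i\theta}e^{\chi_\infty B}$.

We have $P^du=u$. So $\theta$ is rational, since otherwise $P$ is an irrational rotation. Let $b$ be its denominator. The eigenvalues of $P^b$ are positive, so $\sum_{j=0}^{d-1}P^{bj}$ is invertible, and $P^{bd}u=u$ implies $P^bu=u$. Applying $(*)$ to $f_n^b$ gives part 2. The rescaled orbits converge to a closed trajectory of (3) in $\{z\ne0\}$, and their linearized flows converge to (3). This gives parts 1 and 3. ∎

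## 4. Surgery

### 4.1 The surgery coefficient

Let $Y_0$ be the complement of small open tubes around $\Lambda$. Let $\mathfrak l_i,\mathfrak m_i\in H_1(\partial Y_0)$ be the classes of the $t$-circle and the $\varphi$-circle on the $i$-th boundary torus. By Poincaré–Lefschetz duality,
$$K=\ker\bigl(H_1(\partial Y_0;\mathbb Q)\to H_1(Y_0;\mathbb Q)\bigr)$$
is an $m$-dimensional subspace on which the intersection form vanishes.

**Lemma 3.** *For all large integers $p$, the classes $\mathfrak l_i+p\,\mathfrak m_i$ together with $K$ span $H_1(\partial Y_0;\mathbb Q)$.*

*Proof.* The determinant of these $m$ classes in $H_1(\partial Y_0;\mathbb Q)/K$ is a polynomial in $p$. It suffices to show that it is nonzero at $p=\sqrt{-1}$. Suppose $v=\sum a_i(\mathfrak l_i+\sqrt{-1}\,\mathfrak m_i)$ lies in $K\otimes\mathbb C$. Then so does $\bar v$. The intersection numbers $\mathfrak l_i\cdot\mathfrak m_i$ all have the same sign, because all our coordinate systems induce the contact orientation. Hence $0=v\cdot\bar v=\pm2\sqrt{-1}\sum|a_i|^2$, so all $a_i$ vanish. ∎

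Fix such a $p$ which also exceeds $|\theta|+1$ for each of the $m$ numbers $\theta$ from Lemma 1.

### 4.2 The new contact manifold

On the punctured neighborhood $\{r>0\}$ of each $\gamma_i$, introduce coordinates
$$t'=pt-\varphi,\qquad \varphi'=t,\qquad r'=1+pr .$$
The punctured neighborhood becomes $\{1<r'<1+p\pi\delta_0^2\}$, and
$$\lambda_{\rm std}=\frac{1-r'}{p}\,dt'+r'\,d\varphi'.$$
Put $z'=\sqrt{r'/\pi}\,e^{2\pi i\varphi'}$. The formula above defines a smooth contact form on the whole solid torus $\{(t',z'):r'<1+p\pi\delta_0^2\}$, with volume form $p^{-1}dt'\wedge dr'\wedge d\varphi'$.

Glue these solid tori to $Y\setminus\Lambda$. We obtain a closed connected contact manifold $(Y',\xi')$, independent of $n$. As a set,
$$Y'=(Y\setminus\Lambda)\sqcup V_1\sqcup\dots\sqcup V_m,\qquad V_i=\{r'\le1\}.$$
Extend $r=(r'-1)/p$ over $V_i$, where it takes values in $[-1/p,0]$. Define
$$\lambda_n'=\lambda_n\ \text{ on }Y\setminus\Lambda,\qquad \lambda_n'=\frac{T\lambda_{\rm std}}{1+\theta_nr}\ \text{ on }V_i .$$
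For large $n$ this is a smooth contact form with kernel $\xi'$, since $\lambda_n$ is given by the second formula for small $r>0$. The ratios of the forms $\lambda_n'$ to a fixed contact form for $\xi'$ are uniformly bounded. So **(F3) applies to all $\lambda'_n$ with the same $\Gamma$ and $C_0$**.

On $V_i$ the Reeb field is $T^{-1}\bigl(\partial_{\varphi'}+(p-\theta_n)\partial_{t'}\bigr)$. It preserves $r'$. Its only simple closed orbit is the core $\gamma_i'=\{z'=0\}$, which has period $T/(p-\theta_n)$ and irrational rotation number $1/(p-\theta_n)$. The other simple closed orbits of $\lambda'_n$ are exactly those of $\lambda_n$ outside $\Lambda$. In particular $\lambda_n'$ is nondegenerate.

The meridian disk $D_i=\{t'=0\}\subset V_i$ has boundary class $\mathfrak l_i+p\,\mathfrak m_i$. By Stokes's theorem,
$$\int_{D_i}d\lambda_n'=T_i. \tag{4}$$

**Lemma 4.** *There are constants $0<T_-<T_+$ and a finite set $\Theta\subset\mathbb R/\mathbb Z$ with the following property. Given $L,\eta>0$, for all sufficiently large $n$ every simple closed orbit $x$ of $\lambda_n'$ with $\mathcal A(x)\le L$ satisfies*
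$$T_-\le\mathcal A(x)\le T_+,\qquad \operatorname{dist}(\theta(x),\Theta)<\eta,\qquad [x]=0\ \text{ in }H_1(Y';\mathbb Q).$$

*Proof.* The form $\lambda$ has finitely many rotation numbers. So the integers $d$ in Lemma 2 are bounded by some $d_0$ independent of $L$. Choose $T_\pm$ so that $(T_-,T_+)$ contains the limiting periods of the cores and all numbers $d\,\mathcal A(\sigma)$, for $\sigma$ a simple closed orbit of $\lambda$ and $1\le d\le d_0$. Let $\Theta$ consist of the corresponding numbers $d\,\theta(\sigma)$ and the limiting rotation numbers of the cores.

By Lemma 3, the map $H_1(\partial Y_0;\mathbb Q)\to H_1(Y';\mathbb Q)$ is zero. In particular the cores are rationally null-homologous, so they satisfy all three assertions for large $n$.

If the lemma fails, there is therefore a sequence of counterexamples $x_n\subset Y\setminus\Lambda$ to which Lemma 2 applies. Along a subsequence the first two assertions hold, and $x_n$ is homologous in $Y$ to $d\sigma$. By the choice of $\Lambda$, this class is a rational combination of the $[\gamma_i]$. The kernel of $H_1(Y\setminus\Lambda)\to H_1(Y)$ is generated by the $\mathfrak m_i$. So in $Y\setminus\Lambda$ the class of $x_n$ is a rational combination of the $\mathfrak l_i$ and $\mathfrak m_i$. It thus vanishes in $H_1(Y';\mathbb Q)$, a contradiction. ∎

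### 4.3 The Chern class

**Lemma 5.** *The class $c_1(\xi')$ is torsion.*

*Proof.* By (F3) with $k=1$, each $\lambda_n'$ has an orbit set of action at most $C_0$ in the class $\Gamma$. Lemma 4 with $L=C_0$ shows that $\Gamma$ is torsion. Since $c_1(\xi')+2\,\mathrm{PD}(\Gamma)$ is torsion, so is $c_1(\xi')$. ∎

Fix $N\ge1$ and a nowhere vanishing section $\zeta$ of the complex line bundle $(\xi')^{\otimes N}$. For a simple closed orbit $x$ of $\lambda_n'$, set
$$\rho(x)=\theta_\tau(x)-\tfrac1N\operatorname{wind}_\tau(\zeta|_x)\in\mathbb R .$$
This does not depend on $\tau$. Computing the relative Chern number of $(\xi')^{\otimes N}$ with $\zeta$ gives, for a curve $C$ from $\alpha$ to $\beta$,
$$c_\tau(C)+\sum_{\rm ends}\pm\, q\,\theta_\tau(x)=\rho(\alpha)-\rho(\beta). \tag{5}$$

**Lemma 6.** *There is a constant $C_1$ such that $|\rho(x)|\le C_1$ for all large $n$ and all simple closed orbits $x$ of $\lambda_n'$ with $\mathcal A(x)\le T_+$.*

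*Proof.* The assertion is clear for the cores. Suppose $|\rho(x_n)|\to\infty$ for some other orbits $x_n$, and apply Lemma 2. If $\sigma\not\subset\Lambda$, then the orbits and their linearized flows converge in $Y\setminus\Lambda$, so $\rho(x_n)$ converges.

If $\sigma\subset\Lambda$, then $x_n$ lies in a fixed compact thickened torus $\{0\le r\le r_0\}\subset Y'$. There $\partial_r$ defines a trivialization $\tau$ of $\xi'$. The number $\operatorname{wind}_\tau(\zeta|_{x_n})$ depends only on the homology class of $x_n$ in the thickened torus, which is bounded by part 3 of Lemma 2. The number $\theta_\tau(x_n)$ is the rotation number in the trivialization $dz$ minus the winding number of $z$, so it is bounded too. In both cases we have a contradiction. ∎

## 5. Small energy forces large action

Fix $y\in Y\setminus\Lambda$ on a non-closed orbit of $\lambda$. Choose points $y_n\to y$ such that $y_n$ lies on no closed orbit of $\lambda_n'$. Choose generic almost complex structures $J_n$ for $\lambda_n'$ whose restrictions to $\xi'$ converge smoothly. On $X=\mathbb R\times(Y\setminus\Lambda)$ they converge in $C^\infty_{\rm loc}$ to an almost complex structure $J$ for $\lambda$.

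**Lemma 7.** *For every $A_0$ there is $\varepsilon>0$ such that the following holds for all large $n$. If a $J_n$-curve $C$ from $\alpha$ to $\beta$ passes through $(0,y_n)$ and $E(C)<\varepsilon$, then $\mathcal A(\alpha)>A_0$.*

*Proof.* Otherwise there are such curves $C_n$, along a sequence $n\to\infty$, with positive action at most $A_0$ and $E(C_n)\to0$. Define positive measures $\mu_n$ on $X$ by
$$\mu_n(f)=\int_{C_n}f\,ds\wedge\lambda_n .$$
By Stokes's theorem, the integral of $\lambda'_n$ over any regular level of $s|_{C_n}$ is at most $A_0$. So $\mu_n(\{s\in I\})\le A_0|I|$ for every interval $I$. A subsequence converges weakly to a measure $\mu$ satisfying the same bound.

For the metric $ds^2+\lambda_n^2+d\lambda_n(\cdot,J_n\cdot)$, the area form of $C_n$ is $ds\wedge\lambda_n+d\lambda_n$. Thus the areas are locally bounded, and $\mu$ is also the limit of the area measures. Let $B_\delta$ be the closed ball of radius $\delta$ about $(0,y)$ in the limit metric. The monotonicity lemma gives $a_0>0$ such that
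$$\mu(B_\delta)\ge a_0\delta^2\qquad\text{for all small }\delta. \tag{6}$$

We claim that $\mu$ is invariant under the flow of $R$. Let $f\in C_c^\infty(X)$. Let $R_n$ be the Reeb field of $\lambda_n$, and let $\pi_n$ be the projection to $\xi$ along $\partial_s$ and $R_n$. Stokes's theorem gives
$$0=\int_{C_n}df\wedge ds=-\mu_n(R_nf)+\int_{C_n}(df\circ\pi_n)\wedge ds .$$
A unit tangent vector $v$ to $C_n$ satisfies $|\pi_nv|^2=d\lambda_n(v,J_nv)$. By the Cauchy–Schwarz inequality and the area bound, the last integral is $O(E(C_n)^{1/2})$. Hence $\mu(Rf)=0$. The flow of $R$ on $X$ is complete, so the claim follows.

Now let $\ell>0$ be arbitrary. Since the orbit of $y$ is not closed, there is an embedded flow box $D\times[-1,\ell+1]\subset Y\setminus\Lambda$, with $D$ a small disk tangent to $\xi$ at $y$. For small $\delta$ we have
$$B_\delta\subset[-\delta,\delta]\times D\times(-2\delta,2\delta).$$
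The images of $B_\delta$ at the times $0,4\delta,8\delta,\dots$ in $[0,\ell]$ are disjoint, and there are at least $\ell/(4\delta)$ of them. They all lie in $\{|s|\le\delta\}$. Invariance and (6) give
$$\frac{\ell}{4\delta}\,a_0\delta^2\le2\delta A_0 .$$
This is false for $\ell>8A_0/a_0$. ∎

## 6. A cylinder of small energy

### 6.1 The contribution of an end to the index

Write $\{\cdot\}$ for the fractional part. For an end $e$ of sign $\pm$ at $x^q$, put
$$\Delta(e)=\begin{cases}2-2\{\pm q\theta(x)\}&\text{if $x$ is elliptic,}\\ 1&\text{if $x$ is hyperbolic.}\end{cases}$$
In both cases $1\pm CZ_\tau(x^q)=\Delta(e)\pm2q\theta_\tau(x)$. By (1) and (5), a connected curve of genus $g$ from $\alpha$ to $\beta$ in $\mathbb R\times Y'$ satisfies
$$\operatorname{ind}(C)=2g-2+\sum_e\Delta(e)+2\rho(\alpha)-2\rho(\beta). \tag{7}$$

For irrational $\theta$, call a pair $(\pm,q)$ *admissible* if $\{\pm q\theta\}<\{\pm j\theta\}$ for all $1\le j<q$. The following consequence of the partition conditions is well known.

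**Lemma 8.** *For a curve as in (F2), the sign and multiplicity of each end at an elliptic orbit $x$ form an admissible pair for $\theta(x)$.*

*Proof.* It suffices to treat positive ends. Define the *gap* of $(j,l)$ to be $j\theta-l$. All edges of the path in (F2) have slope less than $\theta$, so along it the gap increases from $0$ to $\{M\theta\}<1$. Thus if $P$ and $P+v$ are consecutive lattice points on the path and $v$ has width $q$, the gap of $v$ is $\{q\theta\}$.

Suppose $\{j\theta\}<\{q\theta\}$ for some $1\le j<q$, and let $v'=(j,\lfloor j\theta\rfloor)$. The lattice points $P+v'$ and $P+v-v'$ have positive gap, so they lie on or below the path. Their midpoint is $P+v/2$, so both lie in the interior of the segment from $P$ to $P+v$. This contradicts the choice of $P$ and $P+v$. ∎

We want every end to contribute a definite amount, and every end of large multiplicity to contribute almost $2$ or more. Near a rational rotation number, $\Delta$ does not have these properties. A correction that is linear in the multiplicity restores them.

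**Lemma 9.** *There are $c\in(0,1]$ and $q_0\ge2$, depending only on $\Theta$, with the following property. For every $q_1$ there is $\eta>0$ such that, for each irrational $\theta$ within $\eta$ of $\Theta$, there is $\kappa(\theta)\in[-1,1]$ for which the weight*
$$w=2-2\{\pm q\theta\}\mp\kappa(\theta)\,q$$
*of every admissible pair $(\pm,q)$ with $q\le q_1$ satisfies*
$$w\ge c,\qquad\text{and}\qquad w\ge2-c/4\ \text{ if }q\ge q_0 .$$

*Proof.* Let $c$ be the least of the numbers $\operatorname{dist}(\theta_*,\mathbb Z)$ for irrational $\theta_*\in\Theta$, and $1/(2b^2)$ for rational $a/b\in\Theta$ in lowest terms. We treat each element of $\Theta$ separately, and then take the largest $q_0$ and the smallest $\eta$.

*Near an irrational $\theta_*$.* Take $\kappa=0$. For small $\eta$, admissibility gives $\{\pm q\theta\}\le\{\pm\theta\}\le1-c/2$, so $w\ge c$. Choose positive integers $j_\pm$ with $0<\{\pm j_\pm\theta_*\}<c/8$. These inequalities persist for $\theta$ near $\theta_*$. Take $q_0>j_\pm$. For $q\ge q_0$, admissibility gives $\{\pm q\theta\}<c/8$, so $w\ge2-c/4$.

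*Near a rational $a/b$.* Take $q_0=4b^2$ and $\eta<1/(2bq_1)$. Changing the signs of $\theta$ and $\kappa$ exchanges positive and negative pairs. So we may assume that $\theta=a/b+u$ with $0<u<\eta$. Take $\kappa=1/(2b^2)$. For $q\le q_1$ we have
$$\{q\theta\}=\{qa/b\}+qu\le1-\frac1{2b}.$$
If $b<q\le q_1$, then $\{q\theta\}\ge qu>bu=\{b\theta\}$. So an admissible positive pair has $q\le b<q_0$, and its weight is at least $1/b-\kappa b=1/(2b)\ge c$. A negative pair has weight at least $\kappa q$. This is at least $c$, and it is at least $2$ when $q\ge q_0$. ∎

### 6.2 Averaging along a chain

**Proposition 10.** *There are $L$ and $n$ such that every simple closed orbit of $\lambda_n'$ of period at most $L$ has period in $[T_-,T_+]$, and such that there is an embedded $J_n$-holomorphic cylinder $C$ with the following properties:*

- *$\operatorname{ind}(C)=I(C)=2$.*
- *$C$ has a positive end at $x_+^{q_+}$ and a negative end at $x_-^{q_-}$, where $x_\pm$ are elliptic.*
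- *$2T_+<q_-\mathcal A(x_-)<q_+\mathcal A(x_+)\le L$.*
- *$E(C)<\min(T_-,T_1,\dots,T_m)$.*

*Proof.* We choose constants in the following order.

1. Take $c,q_0$ from Lemma 9, and set $A_0=5q_0T_+/c+1$.
2. Take $\varepsilon$ from Lemma 7, and decrease it so that $\varepsilon<\min(1,T_-,T_1,\dots,T_m)$.
3. Take $k$ so large that, with $L=C_0\sqrt k$,
$$\Bigl(k-\frac L\varepsilon\Bigr)\Bigl(4+\frac c2\Bigr)>4k+\frac{2(2C_1+1)L}{T_-}. \tag{8}$$
4. Take $\eta$ from Lemma 9 with $q_1=L/T_-$.
5. Take $n$ so large that Lemmas 4, 6 and 7 apply with these constants.

Let $\alpha_0,\dots,\alpha_k$ and $C_1',\dots,C_k'$ be the generators and curves given by (F3) for $\lambda_n'$, $J_n$ and $y_n$. Every simple orbit in an $\alpha_j$ has period at most $L$, so Lemmas 4 and 6 apply to it. The multiplicities in each $\alpha_j$ sum to at most $q_1$.

Put $\kappa(x)=\kappa(\theta(x))$ for elliptic $x$, and $\kappa(x)=0$ for hyperbolic $x$. Give an end $e$ of sign $\pm$ at $x^q$ the weight
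$$w(e)=\Delta(e)\mp\kappa(x)q .$$
A hyperbolic end of $C_j'$ has $w=1$. It also has $q=1$, because the $\alpha_j$ are ECH generators. Elliptic ends are covered by Lemmas 8 and 9. So every end has weight at least $c$, and every end of multiplicity at least $q_0$ is elliptic and has weight at least $2-c/4$.

Define
$$W_j=2\,\mathrm{genus}(C_j')+\sum_{\text{ends $e$ of }C_j'}w(e)\ \ge0,\qquad \Phi=2\rho+\kappa .$$
Trivial cylinders contribute equally to $\alpha_j$ and $\alpha_{j-1}$. So (7) and $\operatorname{ind}(C_j')=2$ give
$$W_j=4-\Phi(\alpha_j)+\Phi(\alpha_{j-1}).$$
Since $|\Phi(\alpha_j)|\le(2C_1+1)L/T_-$, the sum $\sum_jW_j$ is at most the right side of (8). The energies of the $C_j'$ sum to at most $L$, so at least $k-L/\varepsilon$ of these curves have energy less than $\varepsilon$. By (8), one of them, $C=C_j'$, satisfies
$$E(C)<\varepsilon,\qquad W_j<4+c/2 .$$

In particular $C$ has fewer than $5/c$ ends. By Lemma 7 its positive ends have total action greater than $A_0$. Its negative ends therefore have total action greater than $A_0-1=5q_0T_+/c$. All the simple periods involved are at most $T_+$. So $C$ has a positive end and a negative end of multiplicity at least $q_0$.

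These two ends are elliptic, and together they contribute at least $4-c/2$ to $W_j$. A further end, or positive genus, would add at least $c$, contradicting $W_j<4+c/2$. So $C$ is a cylinder. The action of its negative end exceeds $5q_0T_+/c>2T_+$, and its energy is positive because it is not a trivial cylinder. ∎

## 7. Proof of Theorem C

Fix $L$, $n$ and $C$ as in Proposition 10. Let $\mathcal M$ be the space of all $J_n$-holomorphic cylinders from $x_+^{q_+}$ to $x_-^{q_-}$ with ECH index two. All of them have energy $E(C)>0$. The orbit sets $q_\pm x_\pm$ are ECH generators. So by (F1), every element of $\mathcal M$ is embedded and has Fredholm index two.

**Step 1: $\mathcal M/\mathbb R$ is compact.** By SFT compactness, a sequence in $\mathcal M/\mathbb R$ has a subsequence converging to a stable holomorphic building of genus zero with two ends. Every orbit in the building has action at most $L$, so its underlying simple orbit has period in $[T_-,T_+]$.

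There is no nonconstant closed component, by exactness. There is no plane, because a plane has energy at least $T_->E(C)$. The dual graph is a tree with only two external ends, so the building is a chain of cylinders. By stability none of them covers a trivial cylinder.

Each level has $I\ge1$ by (F1), and these indices sum to two. Suppose there are two levels. Then both are embedded with $\operatorname{ind}=I=1$. Let $x^q$ be the orbit between them. Since $CZ_\tau(x_+^{q_+})$ is odd, (1) shows that $CZ_\tau(x^q)$ is even, so $x$ is hyperbolic. By (F2) we have $q\le2$. Thus
$$2T_+\ge q\,\mathcal A(x)\ge q_-\mathcal A(x_-)>2T_+,$$
which is impossible. So the limit has one level and belongs to $\mathcal M/\mathbb R$.

**Step 2: the cylinders sweep out $Y'\setminus(x_+\cup x_-)$.** Let $S\subset Y'$ be the union of the projections of the cylinders in $\mathcal M$. By (F4), evaluation at any point of such a cylinder maps the tangent space of $\mathcal M$ injectively, hence isomorphically, to the normal plane. So the union of the cylinders is open in $\mathbb R\times Y'$, and $S$ is open and nonempty.

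SFT convergence without breaking implies uniform convergence of the projected cylinders, including their limit circles. So Step 1 shows that $S\cup x_+\cup x_-$ is closed. The complement of $x_+\cup x_-$ in $Y'$ is connected and dense. It is therefore contained in $S$.

**Step 3: crossing a solid torus costs too much energy.** Since $m\ge3$, some core $\gamma_i'$ is different from $x_+$ and $x_-$. Then $x_\pm$ are disjoint from $V_i$. By Step 2, some cylinder $C'\in\mathcal M$ meets $\mathbb R\times\gamma_i'$. The part of $C'$ over $V_i$ is compact. By positivity of intersections, the intersection number $\iota$ of $C'$ with $\mathbb R\times\gamma_i'$ is at least one.

Let $h:[0,1]\to[0,1]$ be smooth and zero near $1$. Define $\omega=h(r')\,d\lambda_n'$ on $V_i$, extended by zero. The Reeb field preserves $r'$, so its contraction with the three-form $d\omega$ vanishes. Hence $\omega$ is closed. Being compactly supported in the interior of $V_i$, it represents $\int_{D_i}\omega$ times the Thom class of $\gamma_i'$. Since $d\lambda_n'$ is nonnegative on $C'$ and on $D_i$,
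$$E(C)=E(C')\ge\int_{C'}\omega=\iota\int_{D_i}\omega\ge\int_{D_i}h(r')\,d\lambda_n' .$$
Letting $h$ increase to $1$ on $[0,1)$ and using (4), we obtain $E(C)\ge T_i$. This contradicts Proposition 10.

Therefore $\lambda$ has no non-closed orbit. This proves Theorem C, and with it Theorem A. ∎
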